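\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem*{mainagain}{Theorem~\ref{thm:main}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bis}{\#\mathrm{BIS}}
\newcommand{\sat}{\#\mathrm{SAT}}
\newcommand{\Spin}{\#\mathrm{Spin}}
\newcommand{\leap}{\le_{\mathrm{AP}}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\examplebox}[1]{\medskip\noindent\fbox{\parbox{\dimexpr\textwidth-2\fboxsep-2\fboxrule}{#1}}\medskip}

\newcommand{\MainStatement}{Let $\cA$ be a language and let $\Delta\ge3$.
\begin{enumerate}[i)]
\item If no class of $\cA$ is active, then $\Spin_\Delta(\cA)$ has an FPRAS.
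\item Otherwise, if no active class is frustrated, then $\Spin_\Delta(\cA)$ is $\bis$-equivalent.
\item Otherwise, $\Spin_\Delta(\cA)$ is $\sat$-equivalent. Moreover, for some $\eta>0$ it is NP-hard to approximate within a factor $e^{\eta n}$ on $n$-vertex graphs.
\end{enumerate}}

\title{The Complexity of Approximating Bounded-Degree\\ Spin Systems with External Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{spin system} weights the assignments of $q$ spins to the vertices of a graph, using an interaction matrix on each edge and an external field at each vertex. When the fields are arbitrary and the degrees are unbounded, the complexity of approximating the partition function is known. We give a complete trichotomy for every degree bound $\Delta\ge3$, every $q$ and every finite set of non-negative rational matrices: the problem has an FPRAS, is $\bis$-equivalent, or is $\sat$-equivalent. The criterion is explicit, and it covers hard constraints and the critical point. In particular, the ferromagnetic Potts model with $q\ge3$ spins and arbitrary fields has an FPRAS if its edge weight is at most $\Delta/(\Delta-2)$, and is NP-hard to approximate otherwise.
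\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a graph whose edges have been oriented. Suppose that each edge $e$ carries a non-negative $q\times q$ matrix $A_e$, and that each vertex $v$ carries a non-negative vector $\lambda_v$ of length $q$, called its \emph{field}. The \emph{partition function} of this spin system is
\begin{equation}\label{eq:Z}
Z=\sum_{\sigma\colon V\to[q]}\ \prod_{v\in V}\lambda_v(\sigma_v)\prod_{e=(u,v)\in E}A_e(\sigma_u,\sigma_v).
\end{equation}
For example, the \emph{Potts model} with edge weight $\omega$ uses the matrix with $\omega$ on the diagonal and $1$ elsewhere. It is \emph{ferromagnetic} if $\omega>1$, and for $q=2$ it is the \emph{Ising model}.

A \emph{language} is a finite set $\cA$ of non-negative rational $q\times q$ matrices. Since edges can be reversed, we always assume that $\cA$ is closed under transposition. We study $\Spin_\Delta(\cA)$, the problem of approximating $Z$ when the matrices come from $\cA$, the fields are arbitrary and $G$ has maximum degree at most $\Delta$. In the terminology of constraint satisfaction, this is a conservative weighted counting CSP of arity two and bounded degree.

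Our classification uses the three standard outcomes of approximate counting~\cite{DGGJ}. A problem may have a fully polynomial randomised approximation scheme (FPRAS). It may be equivalent, under approximation-preserving (AP) reductions, to $\bis$, which asks for the number of independent sets of a bipartite graph. Or it may be equivalent to $\sat$, in which case an FPRAS would imply $\mathrm{NP}=\mathrm{RP}$.

Without a degree bound, Chen et al.~\cite{CDG} classified all languages. The strength of an interaction plays no role there, since it can be increased by repetition. With a degree bound, phase transitions matter. They are well understood for two spins, but to our knowledge no classification at a fixed degree bound was known for $q\ge3$. In this work we give one for all $q$ and all $\Delta\ge3$. (For $\Delta\le2$, matrix multiplication computes $Z$ exactly.)

We begin with two examples. Consider
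\begin{equation}\label{eq:examples}
P=\begin{pmatrix}2&1&1\\1&2&1\\1&1&2\end{pmatrix}
\qquad\text{and}\qquad
X=\begin{pmatrix}2&1&0&0\\1&2&0&0\\0&0&2&3\\0&0&3&2\end{pmatrix}.
\end{equation}
Both matrices give $\sat$-equivalent problems on general graphs, and both give problems with an FPRAS for $\Delta\le4$. The Potts matrix $P$ becomes $\sat$-equivalent as soon as $\Delta=5$. The matrix $X$ is $\bis$-equivalent for $\Delta\in\{5,6\}$ and $\sat$-equivalent for $\Delta\ge7$. So the answer is not determined by a single threshold together with the unbounded-degree classification. Our NP-hardness proof needs an interaction strong enough to create two phases, and it needs frustration to make neighbouring phases disagree. In $P$ these two features can be combined. In $X$, for $\Delta\in\{5,6\}$, they belong to pairs of spins that cannot influence each other.

We now describe the criterion informally (see Definition~\ref{def:classes} for the details). A non-singular $2\times2$ submatrix links the pair of spins indexing its rows to the pair indexing its columns. This divides the pairs of spins into \emph{classes}. The strength of a link is its \emph{cross-ratio}, which is the larger of its two diagonal products divided by the smaller. Let
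\[
\theta_\Delta=\Bigl(\frac{\Delta}{\Delta-2}\Bigr)^2 .
\]
\begin{itemize}
\item A class is \emph{active} if it has a link of cross-ratio greater than $\theta_\Delta$, and it supports some interaction that does more than copy a binary choice.
\item A class is \emph{frustrated} if links of positive determinant lead from one of its ordered pairs $(a,b)$ to $(b,a)$.
\end{itemize}

\begin{thm}\label{thm:main}
\MainStatement
\end{thm}

If there are no hard constraints then all links lie in one class, and the classification has a single threshold.

\begin{cor}\label{cor:positive}
Let $\cA$ be a language whose matrices have positive entries, and let $\Delta\ge3$. If all cross-ratios in $\cA$ are at most $\theta_\Delta$, then $\Spin_\Delta(\cA)$ has an FPRAS. Otherwise it is $\bis$-hard, and it is AP-equivalent to the same problem without a degree bound.
\end{cor}

Goldberg and Jerrum~\cite{GJIsing} showed that the ferromagnetic Potts model with $q\ge3$ and arbitrary fields is $\sat$-equivalent. We determine exactly where this hardness begins.

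\begin{cor}\label{cor:potts}
Let $q,\Delta\ge3$ and let $\omega>1$ be rational. On graphs of maximum degree at most $\Delta$, the $q$-spin Potts model with edge weight $\omega$ and arbitrary fields has an FPRAS if $\omega\le\Delta/(\Delta-2)$, and is $\sat$-equivalent otherwise.
\end{cor}

\subsection{Related Work}

The unbounded-degree classification of Chen et al.~\cite{CDG} is stated as Theorem~\ref{thm:CDG} below. Goldberg and Jerrum~\cite{GJPNAS} gave a version for a single symmetric matrix. Galanis, Goldberg and Jerrum~\cite{GGJ} classified the unweighted problem of counting list $H$-colourings, and extended their trichotomy to degree bounds $\Delta\ge6$. Both~\cite{GJPNAS} and~\cite{GGJ} use paths as gadgets, as we do. Graphs on pairs of domain elements also underlie the classifications of conservative optimisation problems by Takhanov~\cite{Takhanov} and by Kolmogorov and \v{Z}ivn\'y~\cite{KZ}.

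For antiferromagnetic two-spin systems, the uniqueness threshold of the regular tree separates efficient approximation~\cite{Weitz,LLY} from NP-hardness~\cite{Sly,SlySun}. Cai et al.~\cite{Cai} proved $\bis$-hardness beyond this threshold on bipartite graphs, and we use both their theorem and their gadget. Galanis, \v{S}tefankovi\v{c} and Vigoda~\cite{GSV} proved hardness for antiferromagnetic systems with more spins.

The closest algorithmic work is by Li and Yang~\cite{LiYang}. They prove spatial mixing for positive multi-spin systems with arbitrary fields under a condition on Birkhoff's contraction coefficient. With the bound $\Delta-1$ on the connective constant, their condition says that all cross-ratios are strictly below $\theta_\Delta$. We claim no novelty for that range. At the critical point, polynomial mixing was proved for the Ising and hard-core models by Chen, Chen, Yin and Zhang~\cite{CCYZ}, and for antiferromagnetic two-spin systems by Chen, Ju, Miao, Yin and Zhang~\cite{CJMYZ}. We adapt their method, which weakens the interactions along a localisation scheme~\cite{ChenEldan}, to any number of spins.

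\subsection{Preliminaries}

We write $[q]=\{1,\dots,q\}$. Logarithms are natural. Input graphs have no loops but may have parallel edges. Our problem is the following.

\begin{description}\setlength{\itemsep}{0pt}
\item[Name:] $\Spin_\Delta(\cA)$.
\item[Input:] An oriented graph $G$ of maximum degree at most $\Delta$, a matrix $A_e\in\cA$ for each edge $e$, and a field $\lambda_v\in\mathbb Q_{\ge0}^q$, written in binary, for each vertex $v$.
\item[Output:] The partition function~\eqref{eq:Z}.
\end{description}

We write $\Spin(\cA)$ if there is no degree bound. The \emph{list} of $v$ is the support $D_v$ of $\lambda_v$. Clearing denominators gives a function in $\#\mathrm P$, so $\Spin(\cA)\leap\sat$ by~\cite{DGGJ}.

For a matrix $M$ and indices $a\ne b$ and $c\ne d$, let $M[ab|cd]$ be the submatrix with rows $a,b$ and columns $c,d$, in this order. If it is non-singular we call it a \emph{link} from $\{a,b\}$ to $\{c,d\}$. Its cross-ratio lies in $(1,\infty]$, and is finite exactly when all four entries are positive. Scaling rows and columns by positive numbers does not change the cross-ratio. A link is \emph{soft} if it has at most one zero entry. Otherwise its non-zero entries form one diagonal, and it is \emph{rigid}.

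A \emph{path matrix} over $\cA$ is a product $A_1L_1A_2\cdots L_{\ell-1}A_\ell$, where $\ell\ge1$, $A_i\in\cA$ and each $L_i$ is a non-negative rational diagonal matrix. It describes a path with fields on its inner vertices. A \emph{positive walk} is a sequence $(a_0,b_0),\dots,(a_\ell,b_\ell)$ such that, for each $i\in[\ell]$, some $A\in\cA$ has $\det A[a_{i-1}b_{i-1}|a_ib_i]>0$. Giving the inner vertices of a path the lists $\{a_i,b_i\}$ realises the product of these links as a link of a path matrix.

\begin{defn}\label{def:classes}
Join two $2$-element subsets of $[q]$ if some matrix in $\cA$ has a link between them. The \emph{classes} of $\cA$ are the connected components of this graph. A class $K$ is
\begin{itemize}\setlength{\itemsep}{0pt}
\item \emph{heavy} if some matrix in $\cA$ has a link from a pair in $K$ with cross-ratio greater than $\theta_\Delta$, and \emph{light} otherwise;
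\item \emph{soft} if some path matrix over $\cA$ has a soft link from a pair in $K$;
\item \emph{active} if it is heavy and soft;
\item \emph{frustrated} if, for some $\{a,b\}\in K$, there is a positive walk from $(a,b)$ to $(b,a)$.
\end{itemize}
A pair is \emph{light} if its class is light.
\end{defn}

A positive walk stays positive if it is traversed backwards, or if all of its pairs are swapped. So in a frustrated class $K$ there is a positive walk from $(a,b)$ to $(b,a)$ for \emph{every} $\{a,b\}\in K$.

\begin{obs}\label{obs:separate}
If $f$ and $g$ are non-constant functions on the same set, then there are $x,y$ with $f(x)\ne f(y)$ and $g(x)\ne g(y)$.
\end{obs}
\begin{proof}
Choose $x,y$ with $f(x)\ne f(y)$. If $g(x)=g(y)$, choose $z$ with $g(z)\ne g(x)$. Then $f(z)$ differs from $f(x)$ or from $f(y)$.
\end{proof}

A $q\times q$ matrix $F$ is \emph{expressible} over a language $\cB$ if there is an instance of $\Spin(\cB)$, with vertices $u$ and $v$, such that $F(a,b)$ is the total weight of the assignments with $\sigma_u=a$ and $\sigma_v=b$. In our notation, the conditions called weak log-modularity and weak log-supermodularity in~\cite{CDG} are the hypotheses of the two parts of the following theorem.

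\begin{thm}[{\cite[Theorem 6]{CDG}}]\label{thm:CDG}
Let $\cB$ be a language and let $U$ be a finite set of non-negative rational vectors. Consider $\Spin(\cB)$ where each field is given as an entrywise product of members of $U$, with the factors listed one by one.
\begin{enumerate}[i)]
\item If no expressible matrix $F$ has a soft link of the form $F[ab|ab]$, then this problem is in $\mathrm{FP}$.
\item If no expressible matrix has such a link with negative determinant, then this problem is $\bis$-easy.
\end{enumerate}
\end{thm}

\subsection{Paper Outline}

Section~\ref{sec:easy} gives the algorithm and the reduction to $\bis$. Its main step shows that light classes can be removed from any instance, even when they are frustrated and are mixed with hard constraints. Section~\ref{sec:hard} contains the hardness results. Theorem~\ref{thm:main} and its corollaries are proved in Section~\ref{sec:final}.

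\section{Easiness Results}\label{sec:easy}

In Section~\ref{sec:mixing} we give an FPRAS for positive matrices with cross-ratios at most $\theta_\Delta$. In Section~\ref{sec:eliminate} we use it as a subroutine to remove the light classes. In Section~\ref{sec:remaining} we show that Theorem~\ref{thm:CDG} applies to what remains.

\subsection{Positive Interactions up to the Threshold}\label{sec:mixing}

For $J\ge0$, a \emph{$J$-system} is a spin system on a graph of maximum degree at most $\Delta$, with non-empty lists, in which every edge matrix, restricted to the lists of its endpoints, is positive and has all cross-ratios at most $e^{4J}$. Real entries are allowed. Its \emph{Gibbs distribution} $\mu$ is the distribution on $\prod_vD_v$ proportional to the terms of~\eqref{eq:Z}. Conditioning on some of the spins gives another $J$-system. Let
\[
J_c=\tfrac14\log\theta_\Delta,\qquad\text{so that}\qquad \tanh J_c=\frac1{\Delta-1}.
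\]
Let $d(\mu,\mu')$ be the least expected Hamming distance under a coupling of $\mu$ and $\mu'$. This is a metric. The first lemma uses recursive coupling, as in~\cite{GMP}.

\begin{lem}\label{lem:coupling}
Let $J<J_c$ and $\tau=\tanh J$. In every $J$-system, for all vertices $u$ and all $a,b\in D_u$,
\[
d\bigl(\mu(\cdot\mid\sigma_u=a),\mu(\cdot\mid\sigma_u=b)\bigr)\le\frac{1+\tau}{1-(\Delta-1)\tau}.
\]
\end{lem}
\begin{proof}
A \emph{small change} at $u$ multiplies $\lambda_u$ by a positive vector whose largest and smallest entries have ratio at most $e^{4J}$. Such a change moves the marginal at $u$ by at most $\tau$ in total variation. Indeed, if the marginal changes at all, then the likelihood ratio has mean $1$ and lies in an interval $[x,y]$ with $x<1<y\le e^{4J}x$. By convexity, the distance is at most
\[
\frac{(y-1)(1-x)}{y-x}\le\frac{(\sqrt y-\sqrt x)^2}{y-x}=\frac{\sqrt y-\sqrt x}{\sqrt y+\sqrt x}\le\tau .
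\]
Let $w=\tau/(1-(\Delta-1)\tau)$. We prove two statements by induction on the number of vertices.
\begin{enumerate}[(1)]
\item The distributions conditioned on $\sigma_u=a$ and on $\sigma_u=b$ are at distance at most $1+w\deg(u)$.
\item A small change at a vertex of degree at most $\Delta-1$ moves $\mu$ by at most $w$.
\end{enumerate}
For (1), delete $u$ and absorb its edges into the fields of its neighbours. Switch from $a$ to $b$ one edge at a time. Each switch is a small change at a vertex of degree at most $\Delta-1$ in $G-u$. So (1) follows from (2) for $G-u$ and the triangle inequality.

For (2), couple the spins at the changed vertex optimally. If they agree, then the two conditional distributions are equal. Otherwise apply (1). The expected distance is at most $\tau(1+(\Delta-1)w)=w$.

The bound in the lemma equals $1+\Delta w$.
\end{proof}

We turn this into a variance bound by the eigenfunction argument of M.-F.~Chen (see~\cite[Theorem 13.1]{LP}). For an edge $e$, let $\sigma_e$ be the pair of spins at its endpoints.

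\begin{lem}\label{lem:edges}
Consider a $J$-system on $n$ vertices with $J<J_c$. Let $W$ be the minimum of $n$ and the bound in Lemma~\ref{lem:coupling}. Then every real function $f$ satisfies
\[
\sum_{e\in E}\Var_\mu\bigl(\E_\mu[f\mid\sigma_e]\bigr)\le\Delta W\,\Var_\mu f .
\]
\end{lem}
\begin{proof}
The operator $Tf=\sum_e\E_\mu[f\mid\sigma_e]$ is a sum of orthogonal projections on the space of mean-zero functions. For $f$ in this space, the left-hand side is $\langle f,Tf\rangle_\mu$. So it suffices to bound the eigenvalues of $T$.

Let $Tg=\kappa g$, where $g\ne0$ has mean zero. Let $L>0$ be the largest change in $g$ caused by changing one spin. If $\sigma$ and $\sigma'$ differ only at $v$, then only edges at $v$ contribute to $Tg(\sigma)-Tg(\sigma')$. Each contributes at most $LW$ in absolute value, by Lemma~\ref{lem:coupling} applied after conditioning on its other endpoint. Hence $\kappa L\le\Delta LW$.
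\end{proof}

The bound of Lemma~\ref{lem:coupling} diverges at $J_c$, but slowly enough for the following argument.

\begin{lem}\label{lem:poincare}
In every $J_c$-system on $n$ vertices, every real function $f$ satisfies
\[
\Var_\mu f\le e^{16}n^{32}\sum_{v\in V}\E_\mu\Var_\mu\bigl(f\mid\sigma_{V\setminus\{v\}}\bigr).
\]
Consequently, the partition function of $J_c$-systems with rational entries has an FPRAS.
\end{lem}
\begin{proof}
For each edge, fix a row $a_0$ and a column $c_0$ within the lists, and replace $A_e(a,c)$ by
\[
\theta_\Delta\,\frac{A_e(a,c)A_e(a_0,c_0)}{A_e(a,c_0)A_e(a_0,c)}\in[1,\theta_\Delta^2].
\]
Adjust the fields so that $\mu$ is unchanged. Now the entrywise logarithm $r_e=\log A_e$ takes values in $[0,8J_c]$.

Draw $\sigma$ from $\mu$. Given $\sigma$, let each edge $e$ ring at an independent exponential time of rate $r_e(\sigma_e)$. When it rings, reveal $\sigma_e$. Let $\mu_s$ be the distribution of $\sigma$ given everything observed up to time $s\in[0,1]$. An edge stays silent until time $s$ with probability $A_e(\sigma_e)^{-s}$. So in $\mu_s$ the endpoints of the edges that have rung are fixed, and every other edge has the entrywise power $A_e^{1-s}$ as its matrix. Thus $\mu_s$ is the Gibbs distribution of a $(1-s)J_c$-system.

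Let $\tau=\tanh((1-s)J_c)\le1/2$. On $[0,J_c]$ the derivative of $\tanh$ is at least $3/4$, and $(\Delta-1)J_c\ge1$. Therefore
\[
1-(\Delta-1)\tau=(\Delta-1)(\tanh J_c-\tau)\ge 3s/4 .
\]
So for $s>0$, Lemma~\ref{lem:edges} applies to $\mu_s$ with $W\le\min(n,2/s)$.

Let $\Phi(s)=\E\Var_{\mu_s}f$. The process $\E_{\mu_s}f$ is a bounded martingale of finite variation. Hence its second moment grows, and $\Phi$ falls, at the expected rate of its squared jumps. A silent edge $e$ rings and reveals the value $\xi$ at rate $r_e(\xi)\mu_s(\sigma_e=\xi)$. It follows that
\begin{align*}
-\Phi'(s)&=\E\sum_{e\text{ silent}}\sum_{\xi}r_e(\xi)\,\mu_s(\sigma_e=\xi)\bigl(\E_{\mu_s}[f\mid\sigma_e=\xi]-\E_{\mu_s}f\bigr)^2\\
&\le 8J_c\Delta\min(n,2/s)\,\Phi(s).
\end{align*}
The inequality $\operatorname{artanh}x\le x/(1-x^2)$ gives $J_c\Delta\le(\Delta-1)/(\Delta-2)\le2$. Also $\int_0^1\min(n,2/s)\,ds\le1+2\log n$. Integrating, we obtain $\Var_\mu f=\Phi(0)\le e^{16}n^{32}\Phi(1)$.

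Since $\mu_1$ is a product distribution, the Efron--Stein inequality gives
\[
\Phi(1)\le\sum_v\E\,\E_{\mu_1}\Var_{\mu_1}\bigl(f\mid\sigma_{V\setminus\{v\}}\bigr)\le\sum_v\E_\mu\Var_\mu\bigl(f\mid\sigma_{V\setminus\{v\}}\bigr).
\]
The second step holds because further conditioning cannot increase an expected conditional variance. This proves the inequality in the lemma.

It follows that the heat-bath Glauber dynamics has spectral gap at least $e^{-16}n^{-33}$. As $\log(1/\min_\sigma\mu(\sigma))$ is polynomial in the input length, the dynamics mixes in polynomial time. Since $J_c$-systems are closed under conditioning, the reduction from counting to sampling~\cite{JVV} gives an FPRAS.
\end{proof}

\subsection{Removing the Light Classes}\label{sec:eliminate}

Consider an instance of $\Spin_\Delta(\cA)$. For an edge $e$ between $u$ and $v$, let $M_e$ be the restriction of $A_e$ to the lists. When we discuss $e$ from the endpoint $u$, we transpose if necessary so that the rows of $M_e$ are indexed by $D_u$.

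The instance is \emph{reduced} if no $M_e$ has a zero row or a zero column. A spin that indexes such a row or column can be deleted from its list without changing $Z$. So in polynomial time we can either make an instance reduced or find that $Z=0$.

\begin{obs}\label{obs:support}
In a reduced instance, if $\{a,b\}\subseteq D_u$ is light and $e$ is an edge at $u$, then rows $a$ and $b$ of $M_e$ have the same support.
\end{obs}
\begin{proof}
Two non-zero rows with different supports contain a link with a zero entry. Such a link has infinite cross-ratio.
\end{proof}

\begin{defn}
Let $e$ be an edge between $u$ and $v$ in a reduced instance. A \emph{block} of $e$ is a pair of sets $S\subseteq D_u$ and $T\subseteq D_v$ with the following properties.
\begin{itemize}\setlength{\itemsep}{0pt}
\item In $M_e$, every row in $S$ has support $T$, and every column in $T$ has support $S$.
\item The restriction of $M_e$ to $S\times T$ contains a link from a light pair.
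\end{itemize}
We call $(u,S)$ and $(v,T)$ \emph{cells}, and say that the block joins them. A \emph{cluster} is a connected component of the resulting graph on cells.
\end{defn}

\examplebox{As a running example, take $\cA=\{X\}$ from~\eqref{eq:examples} and $\Delta=5$, so that $\theta_\Delta=25/9$. There are three classes. The class of $\{1,2\}$ has cross-ratio $4$. It is active and not frustrated. The class of $\{3,4\}$ has cross-ratio $9/4$. It is frustrated but light. The other four pairs form a class that is heavy but not soft. If $G$ is connected, has an edge and has positive fields, then the cells are the $(v,\{3,4\})$, and they form one cluster.}

\begin{lem}\label{lem:blocks}
The following hold in a reduced instance.
\begin{enumerate}[(1)]
\item Every link of $M_e$ from a light pair lies in a block.
\item In a block $(S,T)$, all cross-ratios are at most $\theta_\Delta$. The light pairs contained in $S$ form a connected graph on $S$, and likewise for $T$.
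\item Two cells at the same vertex are equal or disjoint.
\item If $(u,S)$ is a cell and $e$ is any edge at $u$, then either $e$ has a block with row set $S$, or the rows of $M_e$ indexed by $S$ are all proportional.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let the link be $M_e[ab|cd]$. Both of its pairs are light. By Observation~\ref{obs:support}, rows $a,b$ have a common support $T$ and columns $c,d$ have a common support $S$. Let $z\in T$. The function $M_e(a,\cdot)/M_e(b,\cdot)$ on $T$ takes different values at $c$ and $d$, so its value at $z$ differs from one of them. Hence $\{c,z\}$ or $\{d,z\}$ is linked to $\{a,b\}$, and is light. So column $z$ has support $S$. By symmetry, every row in $S$ has support $T$.

(2) The block is a positive matrix. By Observation~\ref{obs:separate}, applied to ratios of rows, any two pairs of non-proportional rows are linked to a common pair of columns. So all such pairs lie in one class, and this class is light. They form a complete multipartite graph on $S$ with at least two parts, which is connected. The same argument applies to columns.

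(3) Suppose that the cells $(u,S)$ and $(u,S')$ intersect, and let $(S',T')$ be a block of an edge $e'$. By (2) and Observation~\ref{obs:support}, all rows of $M_{e'}$ indexed by $S$ have the same support. One of them lies in $S'$, so this support is $T'$. Thus $S\subseteq S'$. The reverse inclusion is symmetric.

(4) Suppose that these rows are not all proportional. They are non-zero, so by (2) some light pair in $S$ indexes non-proportional rows. By (1) this pair lies in the row set of a block of $e$, and by (3) that row set is $S$.
\end{proof}

Let $\cA'$ consist of the matrices that are obtained from members of $\cA$ by setting some rows and columns to zero, and that have no link from a light pair of $\cA$. This is again a language.

\begin{lem}\label{lem:eliminate}
$\Spin_\Delta(\cA)\leap\Spin(\cA')$.
\end{lem}
\begin{proof}
Make the instance reduced. If it has no block then, by Lemma~\ref{lem:blocks}(1), padding each $M_e$ with zeros gives a member of $\cA'$, and we are done. Otherwise choose a cluster $\cC$. We show how to shrink the lists.

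Say that $\sigma$ \emph{uses} the cell $(u,S)$ if $\sigma_u\in S$. By the definition of a block, an assignment of positive weight uses either all cells of $\cC$ or none.

\medskip\noindent\textbf{Case 1: $\cC$ has two cells at the same vertex.} These cells are disjoint, so no assignment of positive weight uses a cell of $\cC$. We delete the spins of these cells from the lists. This does not change $Z$.

\medskip\noindent\textbf{Case 2: $\cC=\{(v,S_v)\mid v\in V_\cC\}$ for a set $V_\cC$ of vertices.} Let $E_\cC$ be the set of edges that have a block joining two cells of $\cC$. Choose a representative $s_v\in S_v$ for each $v\in V_\cC$. If $e\notin E_\cC$ is an edge at $v\in V_\cC$ and $a\in S_v$, then by Lemma~\ref{lem:blocks}(4) row $a$ of $M_e$ equals $c_{e,v}(a)$ times row $s_v$, for some $c_{e,v}(a)>0$. Define
\[
Z_\cC=\sum_{\sigma\in\prod_{v\in V_\cC}S_v}\ \prod_{v\in V_\cC}\Bigl(\lambda_v(\sigma_v)\prod_{e\notin E_\cC,\ e\ni v}c_{e,v}(\sigma_v)\Bigr)\prod_{e\in E_\cC}M_e(\sigma_e).
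\]
For each $v\in V_\cC$, delete $S_v\setminus\{s_v\}$ from $D_v$. Set $\lambda_v(s_v)=1$ for all such $v$ but one, where we use the value
\begin{equation}\label{eq:newweight}
Z_\cC\Big/\prod_{e=(u,v)\in E_\cC}M_e(s_u,s_v).
\end{equation}

We claim that $Z$ is unchanged. Assignments that use no cell of $\cC$ keep their weights. For the others, fix the spins outside $V_\cC$. On every edge $e\notin E_\cC$, replacing the spin $\sigma_v\in S_v$ by $s_v$ extracts the factor $c_{e,v}(\sigma_v)$. If both endpoints are in $V_\cC$, we do this at each in turn. So the sum over $\prod_vS_v$ is $Z_\cC$ times the weight of the vertices outside $V_\cC$ and the edges outside $E_\cC$, evaluated at the representatives. This is the weight of the single corresponding assignment in the new instance, which proves the claim.

By Lemma~\ref{lem:blocks}(2), $Z_\cC$ is the partition function of a $J_c$-system. So Lemma~\ref{lem:poincare} approximates~\eqref{eq:newweight} within a factor $e^{\pm\delta}$. The new partition function is affine in this weight, with non-negative coefficients. Using the approximation therefore changes $Z$ by a factor of at most $e^{\pm\delta}$.

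\medskip
In both cases $\sum_v|D_v|$ decreases. We make the instance reduced again and repeat, at most $qn$ times. For overall error $\eps$, take $\delta=\eps/(2qn)$, amplify the success probability of each estimate, and call the oracle on the final instance with error $\eps/2$. Each estimate needs only $O(\log(1/\delta))$ significant bits. Each round increases $\sum_v\sum_{a\in D_v}|\log\lambda_v(a)|$ by $O(n)$, because the weights that enter $Z_\cC$ are removed. So all numbers have polynomial length.
\end{proof}

\examplebox{In the running example, $Z_\cC$ is the partition function of an antiferromagnetic Ising model on the spins $3$ and $4$. We estimate it, delete spin $4$ everywhere, and store the estimate in the weight of spin $3$ at one vertex. The frustrated class has now disappeared from the instance.}

\subsection{The Remaining Language}\label{sec:remaining}

Theorem~\ref{thm:CDG} concerns all expressible matrices, whereas Definition~\ref{def:classes} mentions only paths. The next lemma closes this gap. Its proof applies the Fortuin--Kasteleyn expansion~\cite{FK} to a pair of assignments.

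\begin{lem}\label{lem:paths}
Let $F$ be expressible over a language $\cB$, and suppose that $F[ab|ab]$ is a soft link. Then some path matrix $N$ over $\cB$ has a soft link $N[ab|ab]$. If $\det F[ab|ab]<0$, then there is also a positive walk over $\cB$ from $(a,b)$ to $(b,a)$.
\end{lem}
\begin{proof}
Take an instance that expresses $F$ at vertices $u$ and $v$, and let $w(x)$ be the weight of an assignment $x$. We have $u\ne v$, since $F$ is not diagonal. Then
\[
\det F[ab|ab]=\sum_{x,x'}\pm\, w(x)w(x'),
\]
where the sum is over the pairs with $(x_u,x'_u)=(a,b)$ and $\{x_v,x'_v\}=\{a,b\}$, and the sign is positive exactly when $x_v=a$.

Group the terms according to the sets $\{x_z,x'_z\}$ at all vertices $z$. Within a group, a term is specified by ordering each set of size two. The vertex factors of $w(x)w(x')$ do not depend on these orders. Neither does the factor of an edge at which one of the two sets has size one. For any other edge $e=(y,z)$, the factor is one of the two diagonal products of a fixed $2\times2$ submatrix. So it can be written as
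\[
m_e+d_e\cdot\mathbf 1\bigl[\det A_e[x_yx'_y|x_zx'_z]>0\bigr],
\]
where $m_e,d_e\ge0$ depend only on the group.

Expand the product of these factors. The result is a non-negative combination, over edge sets $E'$, of signed counts of the orderings that make the determinant positive on all of $E'$. Swapping $x$ and $x'$ on a connected component of $E'$ preserves this condition. So the signed count is zero unless $E'$ connects $u$ to $v$.

Since $\det F[ab|ab]\ne0$, there are therefore a pair $(x,x')$ whose sign is that of $\det F[ab|ab]$, and a path from $u$ to $v$ along which the pairs $(x_z,x'_z)$ form a positive walk. If the determinant is negative, this walk leads from $(a,b)$ to $(b,a)$.

Keep only this path. At each inner vertex $z$, give weight $1$ to the spins $x_z,x'_z$ and weight $\delta$ to all other spins. Let $N_\delta$ be the resulting path matrix. Then $N_0[ab|ab]$ is a product of links, so $N_\delta[ab|ab]$ is non-singular for small rational $\delta>0$. Moreover $N_\delta(c,d)>0$ whenever $F(c,d)>0$, since an assignment of positive weight can be restricted to the path. So $N_\delta[ab|ab]$ is soft.
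\end{proof}

\begin{lem}\label{lem:unbounded}
Let $\cB$ be a language. If no path matrix over $\cB$ has a soft link, then $\Spin(\cB)$ has an FPRAS. If no soft class of $\cB$ is frustrated, then $\Spin(\cB)\leap\bis$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:paths}, the corresponding hypothesis of Theorem~\ref{thm:CDG} holds. It remains to replace arbitrary fields by products from a fixed finite set. Let $U$ consist of the vectors that have one entry in $\{0,1/3,1/2,2,3\}$ and all other entries equal to $1$.

Let $\delta=\eps/(2n)$. By the pigeonhole principle there are integers $i,j$ of absolute value $O(1/\delta)$ with $0<i\log2+j\log3\le\delta$, and we can find them by search. Baker's theorem~\cite[Theorem 3.1]{Baker} implies that $|i\log2+j\log3|\ge(2+|i|+|j|)^{-C}$ for all $(i,j)\ne(0,0)$, where $C$ is an absolute constant. Hence every positive weight $\lambda$ is within a factor $e^{\pm\delta}$ of $(2^i3^j)^m$ for an integer $m$ with $|m|\le(1+|\log\lambda|)\,\delta^{-O(1)}$. So each field is approximated by a product of polynomially many members of $U$. This changes $Z$ by a factor of at most $e^{\pm\eps/2}$.
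\end{proof}

\begin{lem}\label{lem:easy}
If $\cA$ has no active class, then $\Spin_\Delta(\cA)$ has an FPRAS. If no active class of $\cA$ is frustrated, then $\Spin_\Delta(\cA)\leap\bis$.
\end{lem}
\begin{proof}
Setting rows and columns to zero amounts to multiplying by diagonal $0/1$ matrices. So every link of a path matrix over $\cA'$ is a link of a path matrix over $\cA$. Likewise, every positive walk over $\cA'$ is a positive walk over $\cA$.

Suppose that a path matrix over $\cA'$ has a soft link from $\{a,b\}$. Then the class $K$ of $\{a,b\}$ in $\cA$ is soft. Rows $a$ and $b$ of the first factor of the path matrix are linearly independent, so this factor has a link from $\{a,b\}$. By the definition of $\cA'$, the class $K$ is heavy. Thus $K$ is active. If the class of $\{a,b\}$ in $\cA'$ is frustrated, then so is $K$.

Both statements now follow from Lemma~\ref{lem:eliminate} and from Lemma~\ref{lem:unbounded} with $\cB=\cA'$.
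\end{proof}

\section{Hardness Results}\label{sec:hard}

We proceed in two steps.
\begin{itemize}
\item In Section~\ref{sec:active} we show that an active class simulates a two-spin system beyond its uniqueness threshold, on bipartite graphs. This gives $\bis$-hardness.
\item In Section~\ref{sec:frustrated} we use frustration to make the phases of such systems repel each other. This gives $\sat$-hardness, however weak the links on the frustrated walk may be.
\end{itemize}

The \emph{$(\gamma,\lambda)$-system} has spins $0$ and $1$, the matrix $\bigl(\begin{smallmatrix}1&1\\1&\gamma\end{smallmatrix}\bigr)$ on every edge, and the field $(1,\lambda)$ at every vertex. If $0<\gamma<1/\theta_\Delta$, then it is in the non-uniqueness region of the $\Delta$-regular tree for all $\lambda$ in a non-empty open interval (see~\cite{LLY} and~\cite[Section 1]{Cai}). We use the following results for a rational $\lambda$ in this interval. Part (2) is the balanced gadget of~\cite{Cai}, with error parameter $1/2$, keeping only the terminals on one side.

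\begin{thm}[{\cite[Theorem 2 and Lemma 9]{Cai}}]\label{thm:cai}
Let $\Delta\ge3$ and let $0<\gamma<1/\theta_\Delta$ be rational. There are a rational $\lambda>0$ and reals $0<p_-<p_+<1$ such that the $(\gamma,\lambda)$-system has the following properties.
\begin{enumerate}[(1)]
\item Approximating its partition function on bipartite graphs of maximum degree at most $\Delta$ is $\bis$-hard.
\item For every $t\ge1$ there is a bipartite graph $B$ of maximum degree at most $\Delta$, with a set $T$ of $t$ vertices on one side, each of degree at most $\Delta-1$, such that for all $\xi\in\{0,1\}^T$,
\[
\tfrac18\bigl(Q_+(\xi)+Q_-(\xi)\bigr)\le\mu_B(\sigma_T=\xi)\le\tfrac98\bigl(Q_+(\xi)+Q_-(\xi)\bigr).
\]
Here $\mu_B$ is the Gibbs distribution, and under $Q_\pm$ the coordinates are independent and equal $1$ with probability $p_\pm$.
\end{enumerate}
\end{thm}

\subsection{Languages with an Active Class}\label{sec:active}

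A \emph{gadget} is an instance of $\Spin_3(\cA)$ with two distinguished vertices of degree $1$, its \emph{ends}, whose fields are all-ones vectors. Its matrix is the matrix that it expresses at its ends. Every path matrix is the matrix of a gadget. Gadgets can be reversed, and they can be joined in series with any field at the shared vertex.

\begin{lem}\label{lem:amplify}
If $K$ is an active class, then the matrix of some gadget has a link from a pair in $K$ with positive entries and cross-ratio greater than $\theta_\Delta$.
\end{lem}
\begin{proof}
Since $K$ is heavy, there is a link $M=A[ab|cd]$ of cross-ratio greater than $\theta_\Delta$, with $A\in\cA$ and $\{a,b\}\in K$. If $M$ is positive, then a single edge suffices. Two cases remain.

\medskip\noindent\textbf{Case 1: $M$ has one zero entry.} After reordering, $M=\bigl(\begin{smallmatrix}x&y\\0&z\end{smallmatrix}\bigr)$. A path of length two whose middle vertex has list $\{c,d\}$ realises
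\[
M\begin{pmatrix}s&0\\0&1\end{pmatrix}M^{\mathsf T}=\begin{pmatrix}sx^2+y^2&yz\\yz&z^2\end{pmatrix}.
\]
Its cross-ratio is $1+sx^2/y^2$, which exceeds $\theta_\Delta$ for large $s$.

\medskip\noindent\textbf{Case 2: $M$ is rigid.} Since $K$ is soft, some path matrix has a soft link from a pair in $K$. Prepend a sequence of links from $\{a,b\}$ to that pair. The product of a link and a soft link is soft, because the first factor has a positive diagonal or a positive antidiagonal. So some path realises a soft link $N$ from $\{a,b\}$. Following this path by its reverse realises $NN^{\mathsf T}$. This is a positive link from $\{a,b\}$ to itself. Let $\rho>1$ be its cross-ratio.

We build a ladder. A \emph{rail} is a path with $2k$ edges, each realising $M$, whose lists alternate between $\{a,b\}$ and $\{c,d\}$. As $M$ is rigid, the $k+1$ vertices with list $\{a,b\}$ must all take the same spin. Take two rails. Their first vertices are the ends of the gadget, and we give these all-ones fields. Match the other $k$ vertices with list $\{a,b\}$ on one rail to those on the other, and join each matched pair by a path realising $NN^{\mathsf T}$. The maximum degree is at most $3$. On $\{a,b\}\times\{a,b\}$, the matrix of the ladder is the entrywise $k$th power of $NN^{\mathsf T}$, up to positive scaling of rows and columns. Its cross-ratio $\rho^k$ exceeds $\theta_\Delta$ for large $k$.
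\end{proof}

\begin{lem}\label{lem:simulate}
Let $K$ be an active class. There are a pair $\{a,b\}\in K$ and a rational $0<\gamma<1/\theta_\Delta$ with the following property. Given a rational $\lambda>0$ and a bipartite graph $B$ of maximum degree at most $\Delta$, we can construct in polynomial time an instance of $\Spin_\Delta(\cA)$ that contains the vertices of $B$ with their original degrees, such that summing over the other vertices gives exactly the weights of the $(\gamma,\lambda)$-system on $B$. On a chosen side of $B$, the spins $0$ and $1$ are represented by $a$ and $b$. In particular, $\bis\leap\Spin_\Delta(\cA)$.
\end{lem}
\begin{proof}
Let $N$ be the link from Lemma~\ref{lem:amplify}. Call its rows $a,b$ and its columns $c,d$, ordered so that $\det N<0$. Let $\gamma$ be the reciprocal of its cross-ratio. There are positive rationals $\alpha_a,\alpha_b,\beta_c,\beta_d$ with
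\[
\begin{pmatrix}\alpha_a&0\\0&\alpha_b\end{pmatrix}N\begin{pmatrix}\beta_c&0\\0&\beta_d\end{pmatrix}=\begin{pmatrix}1&1\\1&\gamma\end{pmatrix}.
\]
Replace each edge of $B$ by the gadget, with its first end on the chosen side. Give a vertex of degree $k$ on that side the list $\{a,b\}$ with weights $(\alpha_a^k,\lambda\alpha_b^k)$. On the other side use the list $\{c,d\}$ with weights $(\beta_c^k,\lambda\beta_d^k)$. This gives the required instance. The last statement follows from Theorem~\ref{thm:cai}(1).
\end{proof}

\subsection{Languages with a Frustrated Active Class}\label{sec:frustrated}

The next reduction follows the pattern of Sly~\cite{Sly} and of Sly and Sun~\cite{SlySun}. We connect the phase gadgets by paths that come from a frustrated walk, and then cancel the bias that these paths create.

\begin{lem}\label{lem:sathard}
If $\cA$ has a frustrated active class, then for some $\eta>0$ it is NP-hard to approximate $\Spin_\Delta(\cA)$ within a factor $e^{\eta n}$ on $n$-vertex graphs. Moreover, $\sat\leap\Spin_\Delta(\cA)$.
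\end{lem}
\begin{proof}
Take $a,b,\gamma$ from Lemma~\ref{lem:simulate}, and $\lambda,p_-,p_+$ from Theorem~\ref{thm:cai}. We identify $a$ with $0$ and $b$ with $1$. There is a positive walk from $(a,b)$ to $(b,a)$. It gives a path, the \emph{connector}, whose matrix $C$ on $\{0,1\}\times\{0,1\}$ has negative determinant. Let
\[
Y=\begin{pmatrix}1-p_-&p_-\\1-p_+&p_+\end{pmatrix}\qquad\text{and}\qquad R=YCY^{\mathsf T},
\]
where the rows and columns of $R$ are indexed by $-1$ and $+1$. The entries of $R$ are positive, and $\det R=(\det Y)^2\det C<0$. So there are reals $c_0$, $h$ and $\kappa>0$ such that
\begin{equation}\label{eq:R}
R(\pi,\pi')R(\pi',\pi)=\exp\bigl(c_0+h(\pi+\pi')-\kappa\pi\pi'\bigr)\qquad\text{for }\pi,\pi'\in\{-1,+1\}.
\end{equation}

Let $k$ be a positive integer, to be fixed later. As functions of $\pi$, the quantities $p_\pi$ and $1-p_\pi$ are proportional to $e^{g_1\pi}$ and $e^{g_0\pi}$, where $g_1>0>g_0$. Let $g=\max(g_1,-g_0)$. Choose a spin $i\in\{0,1\}$ and an integer $j\ge0$ with
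\begin{equation}\label{eq:cancel}
|3kh+jg_i|\le g .
\end{equation}
Let $B$ be the graph of Theorem~\ref{thm:cai}(2) for $t=6k+j$. We call the vertices of $T$ its \emph{terminals}.

We reduce from the problem of finding the size $\mathrm{mc}(H)$ of a maximum cut in a $3$-regular graph $H$ on $m$ vertices. For some absolute constant $\delta>0$, it is NP-hard to approximate $\mathrm{mc}(H)$ within an additive error $\delta m$~\cite{BK}.

For each vertex $v$ of $H$, take a copy $B_v$ of $B$, realised by Lemma~\ref{lem:simulate} with the terminals on the chosen side. For each edge $uv$ of $H$, add $k$ connectors from terminals of $B_u$ to terminals of $B_v$, and $k$ connectors in the opposite direction. Use each terminal at most once. This leaves $j$ terminals in each copy. At these, set the weight of spin $1-i$ to zero. The result is an instance of $\Spin_\Delta(\cA)$. Let $Z$ be its partition function, and let $Z_B$ be that of the $(\gamma,\lambda)$-system on $B$.

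Sum over all non-terminal vertices, and apply Theorem~\ref{thm:cai}(2) to each copy. All terms are non-negative, so up to a factor $8^{\pm m}$ we may replace the distribution of the terminals of each $B_v$ by $Q_++Q_-$. Expand this as a sum over phases $\pi_v\in\{-1,+1\}$. Given the phases, the terminals are independent. A connector from $B_u$ to $B_v$ then contributes $R(\pi_u,\pi_v)$, and a restricted terminal of $B_v$ contributes a constant multiple of $e^{g_i\pi_v}$. By~\eqref{eq:R}, $Z$ is within a factor $8^{\pm m}$ of
\[
(c_1Z_B)^m\sum_{\pi\in\{-1,+1\}^{V(H)}}\exp\Bigl((3kh+jg_i)\sum_v\pi_v-k\kappa\sum_{uv\in E(H)}\pi_u\pi_v\Bigr),
\]
where $c_1>0$ depends on $k$ but not on $H$.

If $\pi$ cuts $s$ edges, then $-\sum_{uv}\pi_u\pi_v=2s-3m/2$. The sum has $2^m$ terms. Using~\eqref{eq:cancel}, we obtain
\[
\bigl|\log Z-\alpha m-2k\kappa\,\mathrm{mc}(H)\bigr|\le(g+\log16)\,m
\]
for a constant $\alpha$ that depends on $k$ but not on $H$.

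The constants $g$ and $\kappa$ do not depend on $k$. So we can fix $k$ with $g+\log16+1<k\kappa\delta$. Then $B$ is a fixed graph, and the instance has $O(m)$ vertices. An approximation of $Z$ within a factor $e^m$ determines $\mathrm{mc}(H)$ within $\delta m/2$, given $\alpha$ and $\kappa$. Replacing these constants by sufficiently close fixed rationals keeps the error below $\delta m$. This proves the first statement.

Finally, $\sat$ has an FPRAS relative to an NP oracle~\cite{VV}. So the first statement gives $\sat\leap\Spin_\Delta(\cA)$, as in~\cite{DGGJ}.
\end{proof}

\section{Assembling the Classification}\label{sec:final}

We now restate the main theorem and derive it from the preceding sections.

\begin{mainagain}
\MainStatement
\end{mainagain}
\begin{proof}
Item i) is the first statement of Lemma~\ref{lem:easy}. In item ii), $\bis$-easiness is the second statement of Lemma~\ref{lem:easy}, and $\bis$-hardness is Lemma~\ref{lem:simulate}. Item iii) follows from Lemma~\ref{lem:sathard}, together with $\Spin(\cA)\leap\sat$.
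\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:positive}]
If all cross-ratios are at most $\theta_\Delta$, then every class is light and item i) applies. Suppose otherwise.

We claim that all links lie in one class. As in the proof of Lemma~\ref{lem:blocks}(2), the pairs of non-proportional rows of a positive matrix lie in one class. Now take two matrices in $\cA$ of rank at least $2$. Apply Observation~\ref{obs:separate} to the maps that send a spin to its row, up to proportionality. It shows that some pair indexes non-proportional rows in both matrices. This proves the claim.

This class is heavy and soft, and no other class is soft. If it is frustrated, then $\Spin_\Delta(\cA)$ and $\Spin(\cA)$ are both $\sat$-equivalent. If it is not, then Lemmas~\ref{lem:simulate} and~\ref{lem:unbounded} give $\bis\leap\Spin_\Delta(\cA)\leap\Spin(\cA)\leap\bis$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:potts}]
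The entries of the Potts matrix lie in $\{1,\omega\}$. Its largest cross-ratio is therefore $\omega^2$, attained by the link from $\{1,2\}$ to itself. If $\omega\le\Delta/(\Delta-2)$, then no class is active. Otherwise the class of $\{1,2\}$ is active. It is also frustrated, since
\[
(1,2),\ (3,2),\ (3,1),\ (2,1)
\]
is a positive walk: each of its three determinants equals $\omega-1$. The corollary follows from Theorem~\ref{thm:main}.
\end{proof}

\end{document}
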